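\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[Theorem]{}

\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\D}{\mathbf D}
\newcommand{\Dqc}{\mathbf D_{\mathrm{qc}}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dv}{div}

\title{Abelian fibrations and the derived invariance of orbifold Hodge numbers}
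\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the summands of the orbifold HKR decomposition are
determined by the derived category. A derived equivalence between two
projective orbifolds generically fibers both of them, over a common
base, into Calabi--Yau orbifolds. We prove that all orbifold Hodge
numbers are preserved when these fibers are abelian varieties, or have
abelian index one covers. The dimension and the degenerate fibers are
arbitrary. This proves Kontsevich's conjecture, and answers Popa's
orbifold version of it, whenever the canonical or anticanonical
fibration has fibers of maximal Albanese dimension. It also does so for
all relative Fourier--Mukai partners of abelian fibrations. The proof
uses $p$-adic integration and Tate duality.
\end{abstract}

\section{Introduction}

\begin{para}
Let $\cX$ be a complex projective orbifold with inertia stack $I\cX$.
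From the formality of derived fixed loci, Arinkin, C\u ald\u araru and
Hablicsek~\cite{ACH} deduced the Hochschild--Kostant--Rosenberg (HKR)
isomorphism
\begin{equation}\label{eq:hkr}
 HH_k(\cX)\cong\bigoplus_{i-j=k}H^j(I\cX,\Omega^i)
\end{equation}
for global quotients. It holds for all orbifolds~\cite{FPSS}. The left
side depends only on the derived category $\D(\cX)$. The right side has
a second grading, which is recorded by the \emph{orbifold Hodge numbers}
\[ h^{i,j}_\orb(\cX)=\sum_S h^{i-a(S),\,j-a(S)}(S). \]
Here $S$ runs over the components of $I\cX$, and $a(S)\in\Q$ is the age.
For a variety these are the usual Hodge numbers.

The basic question about \eqref{eq:hkr} is whether these numbers also
depend only on $\D(\cX)$. For varieties this is a conjecture attributed
to Kontsevich, and it would follow from Orlov's conjecture on
motives~\cite{Orl05}. For orbifolds it is a question of
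Popa~\cite[Problem B]{Pop}.
\end{para}

\begin{para}
For varieties the conjecture is known in dimension three by Popa and
Schnell~\cite{PS}, and in dimension four by work of Abuaf and Antieau;
see~\cite{Abu1,Abu2,Ant}. In arbitrary dimension two main cases are
known. If $K$ or $-K$ is big, derived equivalent varieties or orbifolds
are $K$-equivalent~\cite{Kaw02,Kaw04}, and motivic integration
applies~\cite{Yas}. The other case is that of hyperk\"ahler
varieties~\cite{Tae} and, more generally, of factors of holomorphic
symplectic varieties~\cite{Abu2}. For varieties of maximal Albanese
dimension, Caucci and Pareschi~\cite{CP} proved the invariance of the
numbers $h^{0,j}$.
\end{para}

\begin{para}\label{par:def}
Let $\Phi:\D(\cX)\to\D(\cY)$ be an equivalence with kernel $P$. Call two
points of $\cX$ linked if the support of $P$ relates both to one point
of $\cY$, and consider the equivalence relation that this generates. We
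shall see in Proposition~\ref{prop:fib} that its general classes are the
fibers of a smooth proper map from an open substack of $\cX$, and that
they have numerically trivial canonical bundle. We call them the
\emph{Calabi--Yau fibers} of $\Phi$.

We say that $\Phi$ is \emph{of abelian type} if, for some $m\ge1$, the
general Calabi--Yau fiber $F$ has canonical bundle of order $m$ and its
index one cover $\operatorname{Spec}\bigoplus_{i=0}^{m-1}\omega_F^{-i}$
is an abelian variety. The main case is $m=1$, where $F$ is itself
abelian. Allowing $m>1$ adds bielliptic surfaces and orbifolds such as
$[E/\mu_m]$, for $E$ an elliptic curve.
\end{para}

\begin{Theorem}\label{thm:main}
Let $\cX$ and $\cY$ be complex projective orbifolds. If there is an
equivalence $\D(\cX)\cong\D(\cY)$ of abelian type, then
\[ h^{i,j}_\orb(\cX)=h^{i,j}_\orb(\cY)\qquad\text{for all }i,j\in\Q. \]
\end{Theorem}

For many orbifolds every equivalence is of abelian type.

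\begin{Corollary}\label{cor:iitaka}
Let $k$ be an integer with $H^0(\cX,\omega_\cX^k)\neq0$. Assume that the
components of the general fiber of the map defined by $|kK_\cX|$ have
maximal Albanese dimension, or have dimension at most one. Then every
orbifold derived equivalent to $\cX$ has the same orbifold Hodge numbers
as $\cX$.
\end{Corollary}

This applies when the general fiber of the canonical or anticanonical
Iitaka fibration is birational to an abelian variety of any dimension.
It also applies when $\kappa(\pm K_\cX)\geq\dim\cX-1$ and, with $k=0$,
when $\cX$ has maximal Albanese dimension. The next statement includes
Calabi--Yau total spaces.

\begin{Corollary}\label{cor:rel}
Let $\cX\to S\leftarrow\cY$ be surjections onto a variety, and assume
that the general fiber of $\cX\to S$ is birational to an abelian
variety. If an equivalence $\D(\cX)\cong\D(\cY)$ has its kernel
supported on $\cX\times_S\cY$, then $\cX$ and $\cY$ have the same
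orbifold Hodge numbers.
\end{Corollary}

Such partners need not be birational. The threefolds studied by
Addington and Bragg~\cite{AB} are of this kind and have different
fundamental groups. In characteristic three their Hodge numbers differ,
so the hypothesis on the ground field matters.

\begin{para}
The proof does not attempt to split the isomorphism that $\Phi$ induces
on Hochschild homology. Following Batyrev~\cite{Bat99} and
Ito~\cite{Ito}, we read the Hodge numbers off $p$-adic volumes. The idea
of computing these volumes fiber by fiber, using Tate duality, is due to
Groechenig, Wyss and Ziegler~\cite{GWZ}. They start from dual abelian
fibrations with dual gerbes, and impose minimality conditions on the
total spaces. We have no such data, and we extract what is needed from
the kernel.

The kernel matches the two canonical measures near the degenerate
fibers, by a determinant argument of Kawamata~\cite{Kaw02}. The
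resulting identification of volume forms is, up to a constant, the one
given by an isogeny (Lemma~\ref{lem:forms}). Finally, derived equivalent
torsors over a $p$-adic field have the same volume
(Proposition~\ref{prop:local}). The construction of the Calabi--Yau
fibers extends Toda's restriction of equivalences to Iitaka
fibers~\cite{Tod}; see also~\cite{LO}.

We do not prove the conjecture in full. Nothing is claimed when the
index one cover of the Calabi--Yau fiber is, for example, a
hyperk\"ahler or a strict Calabi--Yau manifold.
\end{para}

\begin{para}
Section~\ref{sec:kernels} constructs the Calabi--Yau fibers, and
Section~\ref{sec:local} contains the local computation.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and its
corollaries in Section~\ref{sec:app}.
\end{para}

\begin{para}
\textbf{Conventions.} An orbifold is a connected smooth proper
Deligne--Mumford stack over $\C$ with projective coarse space and
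trivial generic stabilizer. Reflections are allowed. The coarse spaces
of $\cX,\cY,\cU,\cV$ are $X,Y,U,V$. We write $\D$ for the bounded
coherent derived category and $\Dqc$ for the quasi-coherent one, both
with their dg enhancements. Equivalences are given by kernels. This is
automatic for varieties~\cite[Theorem 5.14]{Huy} and for orbifolds
without reflections~\cite{Kaw04}. Functors are derived, and pull-backs
of line bundles to a product are suppressed. A variety or orbifold has
maximal Albanese dimension if a smooth projective birational model does.
\end{para}

\section{Background on Fourier--Mukai kernels}\label{sec:kernels}

In this section $\Phi:\D(\cX)\to\D(\cY)$ is an arbitrary equivalence,
with kernel $P$. We denote by $Z\subset X\times Y$ the image of the
support of $P$.

\begin{para}
The kernels $P^\vee\otimes\omega_\cX[\dim\cX]$ and
$P^\vee\otimes\omega_\cY[\dim\cY]$ of the two adjoints are both inverse
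to $P$. Hence $\cX$ and $\cY$ have the same dimension $n$, and we may
fix an isomorphism
\[ \theta:P\otimes\omega_\cX\xrightarrow{\ \sim\ }P\otimes\omega_\cY. \]
Iterating it gives
$\theta_m:P\otimes\omega_\cX^m\to P\otimes\omega_\cY^m$.
\end{para}

\begin{Lemma}\label{lem:det}
Let $T$ be a smooth projective variety mapping into the support of $P$.
Then $\omega_\cX|_T$ and $\omega_\cY|_T$ are numerically equivalent.

Suppose further that $T$ meets an open substack $\cU\times\cV$ on which
$\theta_m$ is $\mathrm{id}_P\otimes(\sigma\mapsto\sigma')$, where
$\sigma,\sigma'$ generate $\omega_\cU^m,\omega_\cV^m$. Then the rational
sections $\sigma|_T$ and $\sigma'|_T$ have the same divisor.
\end{Lemma}

\begin{proof}
The underived pull-back $G$ to $T$ of some cohomology sheaf of $P$ has
rank $r>0$. The map $\theta_m$ induces
$G\otimes\omega_\cX^m\cong G\otimes\omega_\cY^m$. Take the reflexive
hull of the $r$-th exterior power and cancel the line bundle $\det G$.
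This gives $\omega_\cX^{mr}|_T\cong\omega_\cY^{mr}|_T$. Under the second
hypothesis this isomorphism sends $\sigma^r$ to $\sigma'^r$.
\end{proof}

Every subvariety of $Z$ is dominated by such a $T$, because an orbifold
has a finite cover by a scheme. Thus $K_\cX$ and $K_\cY$, viewed as
$\Q$-Cartier classes on the coarse spaces, have the same degree on every
curve in $Z$.

\begin{Lemma}\label{lem:conn}
The projections $Z\to X$ and $Z\to Y$ are surjective with connected
fibers.
\end{Lemma}

\begin{proof}
The fiber over $x\in X$ is the union of the supports of the objects
$\Phi(\cO_x\otimes\rho)$, where $\rho$ runs over the irreducible
representations of the stabilizer. Each object has endomorphism ring
$\C$, so its support is nonempty and connected. If $\rho'$ occurs in
$\rho\otimes T_x$, there is a nonzero $\Ext^1$ between the two objects,
so their supports meet. The stabilizer acts faithfully on $T_x$, so any
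two irreducibles are joined by such steps. For the other projection use
$\Phi^{-1}$.
\end{proof}

A \emph{chain of length $k$} is a sequence
$x_0,y_1,x_1,\dots,y_k,x_k$ with $(x_{i-1},y_i)\in Z$ and
$(x_i,y_i)\in Z$ for all $i$.

\begin{Proposition}\label{prop:fib}
There are dense open substacks $\cU\subset\cX$ and $\cV\subset\cY$, a
smooth affine variety $B$, and smooth proper maps $f:\cU\to B$ and
$g:\cV\to B$ whose fibers are orbifolds, with the following properties.
\begin{itemize}
\item[(1)] The sets $Z\cap(U\times Y)$ and $Z\cap(X\times V)$ are equal.
This set, denoted by $Z^\circ$, lies in $U\times_BV$.
\item[(2)] For some $k$, any two points in the same fiber of $f$ are
joined by a chain of length $k$.
\item[(3)] The fibers of $f$ have numerically trivial canonical bundle.
\item[(4)] The restriction of $P$ is the kernel of an equivalence
$\Dqc(\cU)\to\Dqc(\cV)$. It induces the identity of
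$HH^0(\cU)=\cO(B)=HH^0(\cV)$. In particular
$\operatorname{End}(P|_{\cU\times\cV})=\cO(B)$.
\end{itemize}
These properties persist when $B$ is shrunk.
\end{Proposition}

\begin{proof}
We use Campana's quotient theorem~\cite{Cam}, \cite[IV.4.16]{Kol}.
Given a proper family of connected closed subsets of a normal projective
variety, it provides a dense open set $U$ and a proper map $f:U\to B$
whose fibers are equivalence classes for the relation that the family
generates. Apply it to the fibers $Z_y\subset X$ of $Z\to Y$.

Each $Z_y$ is contained in $U$ or disjoint from it. Therefore
$V=\{y:Z_y\subset U\}$ is open and nonempty, and the two sets in (1)
agree. The function $f$ is constant on $Z_y$ for $y\in V$. So the image
of $Z^\circ$ in $V\times B$ is proper and bijective over the normal
variety $V$, and is the graph of a morphism $g$. This proves (1). The
map $g$ is proper, since $Z^\circ$ is proper over $B$ and surjects onto
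$V$. The fibers of $f$ and $g$ are connected by Lemma~\ref{lem:conn}.
Shrinking $B$ gives the remaining conditions on $B$, $f$ and $g$.

Let $\Sigma_k$ be the projective scheme of chains of length $k$, and let
$R_k\subset X\times X$ be its image under $(x_0,x_k)$. The increasing
closed sets $R_k$ cover $U\times_BU$. Since $\C$ is uncountable, one of
them contains it. This is (2).

Let $C$ be a curve and $x$ a point in the same fiber. Then
$C\times\{x\}$ is the image of a curve in $\Sigma_k$. By
Lemma~\ref{lem:det}, $x_0^*K_\cX$ and $x_k^*K_\cX$ have the same degree
on that curve. Hence $K_\cX\cdot C=0$, which is (3).

The inverse kernel has the same support as $P$. By (1), the restrictions
of the two kernels are therefore still inverse. On a chart
$[\operatorname{Spec}R/G]$ the group $G$ acts faithfully, so $HH^0$ is
the center $R^G$ of $R\rtimes G$. Hence $HH^0(\cU)=\cO(U)=\cO(B)$, and
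likewise for $\cV$. If the equivalence sends $a\in\cO(B)$ to $a'$, then
$f^*a-g^*a'$ annihilates $P$ and so vanishes on $Z^\circ$. By (1),
$a=a'$.
\end{proof}

\begin{Lemma}\label{lem:lin}
Let $\cU\to B\leftarrow\cV$ be smooth proper families of orbifolds over
a smooth affine variety. Consider an equivalence
$\Dqc(\cU)\to\Dqc(\cV)$ that induces the identity of $HH^0=\cO(B)$. Its
kernel is the push-forward of a perfect complex on $\cU\times_B\cV$.
This complex restricts to an invertible kernel over every field-valued
point of $B$.
\end{Lemma}

\begin{proof}
The Hochschild cohomology of $\cU$ is the self-$\Ext$ of the sheaf
$\Delta_*\cO$, so it vanishes in negative degrees. Thus the
$\cO(B)$-linear structure on $\Dqc(\cU)$ is given by the connective
cover of its center, and the same holds for $\cV$. Hence the equivalence
and its inverse are $\cO(B)$-linear. By \cite[Theorem 1.2]{BFN} they are
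given by mutually inverse kernels on $\cU\times_B\cV$. These are perfect
because the families are smooth and proper, and they remain inverse
after base change.
\end{proof}

\begin{Lemma}\label{lem:ab}
An orbifold $F$ of dimension $d$ is an abelian variety in each of the
following cases.
\begin{itemize}
\item[(1)] The bundle $\omega_F$ is numerically trivial, and global
one-forms generate $\Omega^1_F$ generically.
\item[(2)] $F$ is derived equivalent to an abelian variety.
\end{itemize}
\end{Lemma}

\begin{proof}
(1) The wedge product of $d$ generically independent one-forms is a
nonzero section of a numerically trivial bundle, so it vanishes nowhere.
Thus $\Omega^1_F$ is trivial. The stabilizers act faithfully on its
fibers, so they are trivial. A projective manifold with trivial
cotangent bundle is abelian.

(2) We may assume $d>0$. The Serre functor is a shift, so $\omega_F$ is
trivial and all twisted sectors have dimension at most $d-2$. By
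\eqref{eq:hkr},
\[ 2d=\dim HH_{d-1}(F)=h^{d-1,0}(F)+h^{d,1}(F). \]
By Hodge symmetry and Serre duality both terms equal $h^1(\cO_F)$, which
is therefore $d$. The coarse space has canonical singularities and
trivial canonical class. A resolution thus has Kodaira dimension $0$ and
irregularity $d$, and is birational to an abelian variety
by~\cite{Kaw81}. One-forms pull back to regular forms under rational
maps from a smooth stack to a smooth proper variety, so (1) applies.
\end{proof}

\section{Torsors over $p$-adic fields}\label{sec:local}

\begin{para}\label{par:orlov}
Let $F$ and $F'$ be torsors under abelian varieties $A$ and $A'$ over a
field $K$ of characteristic zero. Let $\Psi:\D(F)\to\D(F')$ be an
equivalence whose kernel is defined over $K$. A geometric point
$z=(a,L)$ of $A\times\hat A$ gives an autoequivalence
$T_z=t_{a*}(-\otimes L)$ over $\bar K$. By Orlov's theorem~\cite{Orl02},
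\cite[\S9.4]{Huy}, there is a unique isomorphism of abelian varieties
\[ \phi:A\times\hat A\xrightarrow{\ \sim\ }A'\times\hat A'
 \qquad\text{with}\qquad \Psi T_z\cong T_{\phi(z)}\Psi . \]
By uniqueness it is defined over $K$. So $A^2$ and $A'^2$ are isogenous
over $K$, and hence so are $A$ and $A'$. We identify top forms on a
torsor with invariant top forms on the group.
\end{para}

\begin{Proposition}\label{prop:local}
In this situation let $K$ be a finite extension of $\Q_p$. Let
$\lambda:A\to A'$ be an isogeny of degree prime to $p$, and let $t'$ be
a top form on $F'$. Then
\[ \int_{F(K)}|\lambda^*t'|=\int_{F'(K)}|t'|. \]
\end{Proposition}

\begin{proof}
We first show that $F$ has a rational point if and only if $F'$ does.
By symmetry, assume $F(K)\ne\emptyset$. Let $\ell\in\hat A'(K)$, and put
$z=\phi^{-1}(0,\ell)$. Since $F$ has a point, every element of
$\hat A(K)$ is the class of a line bundle on $F$, so $T_z$ is defined
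over $K$. The object $M=\Psi T_z\Psi^{-1}(\cO_{F'})$ is defined over
$K$, and over $\bar K$ it is a line bundle of class $\ell$. Thus $M$ is
a line bundle on $F'$ of class $\ell$.

The automorphisms of $M$ that cover translations of $F'$ form a
commutative extension $G$ of $A'$ by $\Gm$. Its class in
$\Ext^1(A',\Gm)=\hat A'(K)$ is $\pm\ell$. The complement of the zero
section of $M$ is a $G$-torsor lifting $F'$. Hence $[F']$ is killed by
the boundary map $H^1(K,A')\to H^2(K,\Gm)$ of this extension. In other
words, $[F']$ is orthogonal to $\ell$ under Tate's pairing
\[ H^1(K,A')\times\hat A'(K)\longrightarrow\operatorname{Br}(K). \]
The pairing is perfect \cite[I.3.4]{Mil} and $\ell$ was arbitrary, so
$[F']=0$.

If neither torsor has a point, both integrals are zero. We may therefore
assume that $F=A$ and $F'=A'$. Let $\mathcal A$ and $\mathcal A'$ be the
N\'eron models, $\F_q$ the residue field, and $d$ the dimension. Scale
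$t'$ so that it generates the invariant top forms on $\mathcal A'$. By
Weil's formula and Lang's theorem,
\[ \int_{A'(K)}|t'|=q^{-d}\,\#\mathcal A'(\F_q)
 =q^{-d}\,\#\mathcal A'^0(\F_q)\cdot c(A'), \]
where $c(A')$ is the number of rational points of the group of
components of the special fiber.

The isogeny $\lambda$ divides multiplication by an integer prime to $p$,
so it is \'etale on N\'eron models. Thus $\lambda^*t'$ is a generator on
$\mathcal A$, and the same formula holds for $A$. Moreover the special
fibers of $\mathcal A^0$ and $\mathcal A'^0$ are isogenous connected
groups, so they have the same number of points.

It remains to compare $c(A)$ and $c(A')$. Grothendieck's pairing between
the component groups of $A$ and $\hat A$ is perfect when the residue
field is finite~\cite{McC}. The invariants and coinvariants of Frobenius
on a finite module have the same order, so $c(A)=c(\hat A)$. The same
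holds for $A'$. The isomorphism $\phi$ now gives $c(A)^2=c(A')^2$.
\end{proof}

The first step is special to local fields. It fails over number
fields~\cite{AAFH}.

\section{The proof of the main theorem}\label{sec:proof}

Let $\Phi$ be of abelian type, with $m$ as in (\ref{par:def}). We use
the notation of Proposition~\ref{prop:fib}, and write $d$ for the
dimension of the fibers. Let $U^\circ\subset U$ be the open set where
the stabilizers are trivial.

\begin{para}\label{par:cover}
By Lemma~\ref{lem:lin} the fibers of $f$ and $g$ over a point of $B$ are
derived equivalent, so their canonical bundles have the same order.
Shrink $B$ so that this order is always $m$, all index one covers of
fibers of $f$ are abelian, and the bundles $T_B$, $\omega_\cU^m$,
$\omega_\cV^m$ are trivial. By Proposition~\ref{prop:fib}(4) we can
choose generators $\sigma$ of $\omega_\cU^m$ and $\sigma'$ of
$\omega_\cV^m$ such that
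\begin{equation}\label{eq:match}
 \theta_m=\mathrm{id}_P\otimes(\sigma\mapsto\sigma')
 \quad\text{on }\cU\times\cV.
\end{equation}

Let $U^\times\to\cU$ be the complement of the zero section in
$\omega_\cU$. It carries a tautological generator $\vartheta$ of the
pull-back of $\omega_\cU$, and a unit $\tau=\vartheta^m/\sigma$. The map
\[ (f,\tau):U^\times\longrightarrow B^\times=B\times\Gm \]
is smooth and proper, and its fibers are the index one covers of the
fibers of $f$. Define $V^\times\to B^\times$ and $\vartheta'$ in the
same way from $\sigma'$.

The symmetric algebra of a line bundle is its tensor algebra. Hence
$\Dqc(U^\times)$ is the category of pairs $(E,\epsilon)$, where
$E\in\Dqc(\cU)$ and $\epsilon:E\to E\otimes\omega_\cU$ is an
isomorphism. So $\Phi$ and $\theta$ define an equivalence
$\Dqc(U^\times)\to\Dqc(V^\times)$ that commutes with push-forward to
$\cU$ and $\cV$. The function $\tau$ acts on a pair as
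$\sigma^{-1}\epsilon^m$. By \eqref{eq:match}, the equivalence therefore
induces the identity of $\cO(B^\times)$. By Lemma~\ref{lem:lin} it has a
perfect kernel $Q$ on $U^\times\times_{B^\times}V^\times$, which is
invertible on every fiber.

By Lemma~\ref{lem:ab}(2) the fibers of $V^\times$ are abelian, like
those of $U^\times$. Thus $U^\times$ and $V^\times$ are varieties, and
they are torsors under abelian schemes $A$ and $A'$ over $B^\times$.
Applying (\ref{par:orlov}) at the generic point gives an isogeny, which
extends over the smooth base to an isogeny $\lambda:A\to A'$. Fix a
generator $\beta$ of $\omega_B$, and write
\[ \vartheta=t\wedge\beta,\qquad\vartheta'=t'\wedge\beta. \]
Here $t$ and $t'$ generate the relative canonical bundles of $U^\times$
and $V^\times$ over $B^\times$.
\end{para}

\begin{Lemma}\label{lem:forms}
There is a constant $c\in\C^\times$ such that $t=c\,\lambda^*t'$.
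\end{Lemma}

\begin{proof}
\emph{Step 1.} Serre duality gives a functional $\int\tr$ on
$\Hom(E,E\otimes\omega[n])$. Since equivalences commute with Serre
functors, there is a natural isomorphism
$\Phi(-\otimes\omega_\cX)\cong\Phi(-)\otimes\omega_\cY$ under which
$\Phi$ preserves these functionals. The isomorphism induced by $\theta$
differs from it by a natural automorphism of the identity functor of
$\D(\cX)$. This automorphism acts on $\cO_\cX$ by a scalar $c_0\ne0$. It
then acts by $c_0$ on each quotient $\cO_x$ with $x\in U^\circ$.

For $\xi\in\C^\times$ let $U_\xi\subset U^\times$ and
$V_\xi\subset V^\times$ be the loci $\tau=\xi$. They are finite \'etale
over $\cU$ and $\cV$, and $\vartheta,\vartheta'$ are $n$-forms on them.
The restriction $Q_\xi$ of $Q$ defines an equivalence $\Phi_\xi$ between
them. Let $z\in U_\xi$ lie over $U^\circ$, and let
$w\in\Ext^n(\cO_z,\cO_z)$. Finite \'etale push-forward preserves the
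trace functional, and turns multiplication by $\vartheta$ into the
structure map $\epsilon$. Therefore
\begin{equation}\label{eq:trace}
 \int_{V_\xi}\tr(\Phi_\xi(w))\,\vartheta'
 =c_0\int_{U_\xi}\tr(w)\,\vartheta ,
\end{equation}
where the traces lie in cohomology with proper supports.

\emph{Step 2.} Take $w=v_1\cdots v_n$ with
$v_i\in T_zU_\xi=\Ext^1(\cO_z,\cO_z)$. The right side of
\eqref{eq:trace} is $\pm c_0\,\vartheta(v_1,\dots,v_n)$. Let
$R=\iota_*Q_\xi$, where $\iota$ embeds $U_\xi\times_BV_\xi$ in
$U_\xi\times V_\xi$. The class $\Phi_\xi(v_i)$ is the Kodaira--Spencer
class of the family $R$ in the direction $v_i$. It is the contraction of
the Atiyah class $\operatorname{at}(R)$ with $v_i$; see~\cite{KM}. These
classes anticommute, and
$\ch_n(R)=\pm\tr(\operatorname{at}(R)^n)/n!$. Hence the left side of
\eqref{eq:trace} is, up to a universal sign, the value on
$(v_1,\dots,v_n)$ of the $n$-form
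\[ \pr_{1*}\bigl(\ch_n(R)\cup\pr_2^*\vartheta'\bigr). \]
Here $\ch_n(R)$ is taken with supports in $U_\xi\times_BV_\xi$, which is
proper over $U_\xi$. So this form equals $\pm c_0\vartheta$.

The embedding $\iota$ has codimension $n-d$ and trivial normal bundle.
Riemann--Roch gives $\ch_n(R)=\iota_*\ch_d(Q_\xi)$. Now divide by
$\beta$ and restrict to the fibers $F,F'$ over a point of $B^\times$. We
obtain
\begin{equation}\label{eq:gamma}
 t=c_1\,\gamma(t'),\qquad
 \gamma=\pr_{1*}\bigl(\ch_d(Q)\cup\pr_2^*(-)\bigr):
 H^d(F',\C)\to H^d(F,\C).
\end{equation}
The constant $c_1\ne0$ does not depend on the point.

\emph{Step 3.} The maps $\gamma$ form a morphism of local systems on
$B^\times$, because $\ch_d(Q)$ is a global class. The maps $\lambda^*$
form an isomorphism between the same local systems, because translations
act trivially on cohomology. Thus $(\lambda^*)^{-1}\gamma$ is a flat
endomorphism, and its characteristic polynomial is constant. It
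preserves the line $H^{d,0}(F')$. Its eigenvalue on that line is
continuous and takes finitely many values, so it is constant. The lemma
follows from \eqref{eq:gamma}.
\end{proof}

\begin{para}
We next express the Hodge numbers through $\sigma$. The divisor
$\frac1m\dv(\sigma)$ on $\cX$ descends to a $\Q$-Cartier divisor $D_X$
on $X$, supported outside $U$. Choose a projective resolution
$\rho:\tilde X\to X$ that is an isomorphism over $U^\circ$, such that
the complement of $U^\circ$ is a simple normal crossing divisor
$\bigcup_jN_j$. Define rational numbers $a_j$ by
\begin{equation}\label{eq:disc}
 \tfrac1m\dv_{\tilde X}(\sigma)=\rho^*D_X+\sum_ja_jN_j .
\end{equation}
These are the discrepancies of the pair formed by $X$ and the branch
divisor of $\cX\to X$. That pair is log terminal, so $a_j>-1$.

Let $N_J^\circ$ be the set of points that lie on $N_j$ exactly for
$j\in J$. Write $e$ for the Hodge--Deligne polynomial. The theorem of
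Batyrev~\cite{Bat2} and Yasuda~\cite{Yas} states that
\begin{equation}\label{eq:stringy}
 \sum_{i,j}(-1)^{i-j}h^{i,j}_\orb(\cX)\,u^iv^j
 =\sum_Je(N_J^\circ;u,v)\prod_{j\in J}\frac{uv-1}{(uv)^{a_j+1}-1}.
\end{equation}
Make the same choices for $\cY$. It suffices to prove that the right
sides of \eqref{eq:stringy} for $\cX$ and $\cY$ agree.

Choose finitely many smooth projective varieties $T$, mapping to the
support of $P$, that dominate the components of $Z$ meeting $Z^\circ$.
By Lemma~\ref{lem:det} and \eqref{eq:match},
\begin{equation}\label{eq:div}
 D_X|_T=D_Y|_T\qquad\text{for each of them.}
\end{equation}
\end{para}

\begin{para}
Stacks play no further role. Our data are finitely many varieties,
morphisms, divisors and forms, the constant $c$, and the complex $Q$
with its inverse. The properties that we use are the invertibility of
$Q$, parts (1) and (2) of Proposition~\ref{prop:fib}, the surjectivity
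of $Z^\circ\to U$ and $Z^\circ\to V$, the fact that the $T$ cover
$Z^\circ$, Lemma~\ref{lem:forms}, \eqref{eq:disc} and \eqref{eq:div}.
All of these spread out over a finitely generated $\Q$-algebra.
Specializing at a general closed point does not change the $a_j$ or the
$e(N^\circ_J)$. We may therefore assume that everything is defined over
a number field $k$.

Choose projective models of $X,Y,\tilde X,\tilde Y$ and the $T$ over
$\cO_k[1/M]$. For $M$ sufficiently divisible the following hold.
\begin{itemize}
\item[--] The maps between these varieties extend to the models.
\item[--] The models of $\tilde X$ and $\tilde Y$ are smooth, with
relative simple normal crossing boundary.
\item[--] Some multiples $lD_X$ and $lD_Y$ extend to Cartier divisors,
and \eqref{eq:disc} and \eqref{eq:div} hold on the models.
\item[--] The numbers $c$ and $\deg\lambda$ are units.
\end{itemize}

Let $K$ be the completion of $k$ at a prime not dividing $M$, with
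residue field $\F_q$. For $x\in U(\bar K)$ put
$\|x\|=|\varphi(x)|^{1/l}$, where $\varphi$ is a local equation of
$lD_X$ at the reduction of $x$. This is a well-defined positive real
number. Define $\|y\|$ for $y\in V(\bar K)$ in the same way from $D_Y$.
\end{para}

\begin{Lemma}\label{lem:height}
There is a function $\nu:B(\bar K)\to\mathbb R_{>0}$ such that
$\|x\|=\nu(f(x))$ and $\|y\|=\nu(g(y))$ for all $x$ and $y$.
\end{Lemma}

\begin{proof}
A point $(x,y)\in Z^\circ(\bar K)$ lifts to one of the $T$, and the lift
extends to an integral point of its model. By \eqref{eq:div},
$\|x\|=\|y\|$. Hence the norm is constant along chains. By
Proposition~\ref{prop:fib}(2) it is constant on the fibers of $f$, which
defines $\nu$. Every $y$ belongs to a pair $(x,y)\in Z^\circ$, and then
$f(x)=g(y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We evaluate
\[ I_X=\int_{U^\circ(K)}\frac{|\sigma|^{1/m}}{\|x\|} \]
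in two ways. On each residue disc of $\tilde X$, equation
\eqref{eq:disc} shows that the integrand is $\prod_j|z_j|^{a_j}$ times
the standard measure, where $z_j$ is a local equation of $N_j$.
Integrating, as in \cite[\S3]{Ito}, gives
\begin{equation}\label{eq:count}
 I_X=q^{-n}\sum_J\#N_J^\circ(\F_q)\prod_{j\in J}\frac{q-1}{q^{a_j+1}-1}.
\end{equation}

For the second evaluation, let $\Xi$ be a set of representatives of the
finite group $K^\times/K^{\times m}$. A point of $U^\circ(K)$ lifts to
$U_\xi(K)$ for exactly one $\xi\in\Xi$, and then in $\#\mu_m(K)$ ways.
On $U_\xi$ we have $|\sigma|^{1/m}=|\xi|^{-1/m}|\vartheta|$. The points
that do not lie over $U^\circ$ form a set of measure zero. Fubini's
theorem and Lemma~\ref{lem:height} give
\[ I_X=\frac1{\#\mu_m(K)}\sum_{\xi\in\Xi}|\xi|^{-1/m}
 \int_{B(K)}\Bigl(\int_{U^\times_{b,\xi}(K)}|t|\Bigr)
 \frac{|\beta|}{\nu(b)} . \]
The same formula holds for $I_Y$, with $V^\times_{b,\xi}$ and $t'$, and
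with the same function $\nu$. The torsors $U^\times_{b,\xi}$ and
$V^\times_{b,\xi}$ are derived equivalent over $K$ through $Q$. By
Lemma~\ref{lem:forms}, $|t|=|\lambda^*t'|$. So the inner integrals are
equal by Proposition~\ref{prop:local}, and $I_X=I_Y$.

Thus the sums in \eqref{eq:count} for $X$ and $Y$ agree at almost all
primes of $k$. Let $r$ be a common denominator of all the discrepancies
on both sides. Multiply the difference of the two sums by the product of
all the factors $q^{a_j+1}-1$ that occur on either side. The result has
the form
\[ \sum_{i=0}^{r-1}q^{i/r}\,\#W_i(\F_q)=0 . \]
Here the $W_i$ are integral combinations of smooth $k$-varieties that do
not depend on the prime. At a prime of degree one $q$ is a prime number,
so the $q^{i/r}$ are linearly independent over $\Q$. Each
$\#W_i(\F_q)$ therefore vanishes at almost all such primes.

Primes of degree one have density one. By Chebotarev's theorem, the
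virtual Galois representation $H^*_c(W_{i,\bar k},\Q_\ell)$ is zero. Its
weights and Hodge--Tate weights determine $e(W_i)$
\cite[\S\S5--6]{Ito}, so $e(W_i)=0$. Finally,
$\sum_i(uv)^{i/r}e(W_i)$ is the difference of the right sides of
\eqref{eq:stringy} for $\cX$ and $\cY$, multiplied by the product of all
the factors $(uv)^{a_j+1}-1$. That difference is therefore zero.
\end{proof}

\section{Applications to fibrations}\label{sec:app}

Both corollaries come from one criterion.

\begin{Lemma}\label{lem:crit}
Let $h:X\dashrightarrow S$ be a dominant rational map that is constant
on the general Calabi--Yau fiber of $\Phi$. Assume that the components
of the general fiber of $h$ have maximal Albanese dimension, or have
dimension at most one. Then $\Phi$ is of abelian type.
\end{Lemma}

\begin{proof}
Let $F$ be a general Calabi--Yau fiber. If $F$ is a point there is
nothing to prove. Suppose that $\dim F=1$. Since $\deg\omega_F=0$,
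either $F$ is an elliptic curve, or it is an orbifold line of type
$(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. The type is constant on
a dense open subset of $B$, and in each case the index one cover is an
elliptic curve.

In the remaining case the fibers of $h$ have maximal Albanese dimension.
Resolve $h$ to a morphism $h':X'\to S$ with $X'$ smooth and projective.
There is a dense open set of points $x\in X'$ with the following
properties: $X'$ and $\cX$ are isomorphic near $x$, the fiber component
$G$ through $x$ is smooth, and $H^0(G,\Omega^1)$ spans $T_x^*G$. A
general $F$ passes through such a point. It then maps rationally to $G$,
and the map is an immersion at $x$. The one-forms of $G$ pull back to
regular one-forms on $F$ that span $T^*_xF$. By
Proposition~\ref{prop:fib}(3) and Lemma~\ref{lem:ab}(1), $F$ is abelian.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iitaka}]
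Let $\Phi$ be any equivalence with source $\D(\cX)$. Its general
Calabi--Yau fiber $F$ is not contained in the base locus of $|kK_\cX|$.
A nonzero section of the numerically trivial bundle
$\omega_\cX^k|_F=\omega_F^k$ vanishes nowhere, so any two sections are
proportional. Hence the map defined by $|kK_\cX|$ is constant on $F$.
Apply Lemma~\ref{lem:crit} and Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rel}]
All the points of a chain lie over the same point of $S$. So $\cX\to S$
is constant on Calabi--Yau fibers, and the same two results apply.
\end{proof}

\begin{para}
The argument also shows what is missing in other cases. Suppose that the
index one covers $F,F'$ of the Calabi--Yau fibers are arbitrary smooth
projective varieties. Formula \eqref{eq:gamma}, Lemma~\ref{lem:height}
and both evaluations of $I_X$ remain valid. The Hodge numbers of $\cX$
and $\cY$ would then agree if one knew that
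\[ \int_{F(K)}|\gamma(t')|=\int_{F'(K)}|t'| \]
for all fibers over $p$-adic fields with $p$ large. For fibers with good
reduction this amounts to the equality of point counts for derived
equivalent Calabi--Yau varieties, which we do not know how to prove.
\end{para}

\end{document}
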